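\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
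\DeclareMathOperator{\Ex}{Ex}

\begin{document}

\title[On the relative mmp in all dimensions]{On the relative Minimal Model Program in mixed characteristic in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that adjoint rings of klt pairs admitting a log resolution are finitely generated in mixed characteristic, in every dimension and for every residue characteristic. Hence such pairs have flips, and they have minimal models when they are of relative general type, in particular over any birational base. For regular schemes these results are unconditional. We also show that the four-dimensional relative Minimal Model Program of Hacon and Witaszek holds for all $p$ and all coefficients, with no hypothesis on resolutions.
\end{abstract}

\maketitle

\section{Introduction}
The minimal model program (mmp) for threefolds is available in positive and in mixed characteristic when the residue characteristics are not too small (see \cite{HX15,Bir16,BW17,BMP,TY23}). Much less is known in higher dimensions. Hacon and Witaszek \cite[Theorem 1.1]{HW23} ran the mmp for a four-dimensional $\Q$-factorial dlt pair $(Y,\Delta)$ over a $\Q$-factorial birational base, with the exceptional locus contained in $\lfloor\Delta\rfloor$. They assume that $p>5$, and that either $\Delta$ has standard coefficients or all pairs birational to $Y$ have log resolutions. The later results on termination in semi-stable families \cite{XX21} and on the cone theorem \cite{Wal26} also concern fourfolds with $p>5$. In this paper we construct flips by a method which is insensitive to the dimension and to $p$.

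All varieties are quasi-projective over a ring $\Lambda$. This is either a Dedekind domain of characteristic zero whose closed points have perfect residue fields of positive characteristic (such as $\mathbb Z$ or $\mathbb Z_p$), or a perfect field of characteristic $p>0$. Mixed characteristic is the main case. Fields are included because divisors in special fibres are defined over them.

\begin{theorem}\label{t-relative}
Let $(Y,\Delta)$ be a $\Q$-factorial dlt pair and let $\pi\colon Y\to X$ be a projective birational morphism to a normal variety. In each of the following cases there is a $(K_Y+\Delta)$-mmp over $X$ which ends with a minimal model.
\begin{enumerate}
\item $(Y,\Delta)$ is klt and admits a log resolution.
\item $(Y,\Delta)$ admits a log resolution, $X$ is $\Q$-factorial, $\Ex(\pi)\subset\lfloor\Delta\rfloor$, and $(X,\pi_*\Delta)$ is log canonical.
\item $\dim Y=4$, $X$ is $\Q$-factorial, and $\Ex(\pi)\subset\lfloor\Delta\rfloor$.
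\end{enumerate}
\end{theorem}
\noindent Case (3) is \cite[Theorem 1.1]{HW23} without its hypotheses on $p$, on the coefficients and on resolutions. In (1) and (2) the dimension is arbitrary, and only the initial pair has to be resolved.

Our key result is the analogue of the finite generation theorem of \cite{BCHM}.

\begin{theorem}\label{t-fg}
Let $(X,\Delta)$ be a klt pair admitting a log resolution, let $f\colon X\to Z$ be a projective morphism, and let $A_1,\dots,A_s$ be $f$-ample $\Q$-divisors. If $D_i$ is a positive Cartier multiple of $K_X+\Delta+A_i$, then the $\OO_Z$-algebra
\[
\bigoplus_{m\in\mathbb N^s}f_*\OO_X(m_1D_1+\dots+m_sD_s)
\]
is finitely generated. So is the canonical algebra of $K_X+\Delta$ when this divisor is $f$-big. In particular, flips of $(X,\Delta)$ exist.
\end{theorem}

\begin{theorem}\label{t-mmp}
Let $(X,\Delta)$ be a $\Q$-factorial klt pair, projective over $Z$, which admits a log resolution. Suppose that, over $Z$, one of $\Delta$ and $K_X+\Delta$ is big, or $K_X+\Delta$ is not pseudo-effective. Then there is a $(K_X+\Delta)$-mmp over $Z$ which ends with a good minimal model or a Mori fibre space.
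\end{theorem}

This gives an unconditional semi-stable mmp in any dimension (cf.\ \cite[Theorem 1.2]{HW23}).

\begin{corollary}\label{c-semistable}
Let $\Lambda$ be a DVR, and let $X$ be regular, flat and projective over $\Lambda$, with reduced special fibre $\Delta$ a simple normal crossing divisor. If the canonical divisor of the generic fibre is big (resp.\ not pseudo-effective), then some $(K_X+\Delta)$-mmp ends with a good minimal model (resp.\ a Mori fibre space).
\end{corollary}

For pl-flips it is enough to resolve the boundary divisor.

\begin{theorem}\label{t-pl}
Let $f\colon X\to Z$ be a projective birational morphism and let $(X,S+B)$ be a plt pair, where $S=\lfloor S+B\rfloor$ is prime and both $-S$ and $-(K_X+S+B)$ are $f$-ample. Assume that the pair induced by adjunction on the normalisation of $S$ admits a log resolution. Then $\bigoplus_{n\geq0}f_*\OO_X(nL)$ is finitely generated for every Cartier divisor $L$. In particular, four-dimensional pl-flips exist.
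\end{theorem}

Two things are not achieved. In dimension at least five we do not prove termination in Theorem \ref{t-relative}(2) when $(X,\pi_*\Delta)$ is not log canonical. We also do not remove the log resolution from Theorem \ref{t-fg}.

\subsection*{The idea of the proof of Theorem \ref{t-fg}}
One reduces to a single big adjoint divisor $L$. The main step is to construct a Zariski decomposition of $L$ on an alteration. Let $\sigma$ be the asymptotic order of vanishing of $L$ along an arc. We adjoin a variable $u$, standing for a uniformiser of the arc, and a variable $t$, recording the degree. A count of jets shows that, unless $\sigma$ is the order of one of finitely many fixed functions, all sections of some $mL$ are initial terms of polynomials in $u,t$ with a large multiplicity along the arc. An extension theorem amplifies this to multiplicity $\delta n$ for sections of $nL$. These sections must then vanish faster than $n\sigma$, which is absurd. The variable $u$ replaces a ramified base change, which would destroy the klt condition.

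The same extension theorem produces enough auxiliary sections to show that the positive part is semiample on fibres of characteristic $p$. We conclude by \cite{BCHM} and \cite{Wit}.

The extension theorem (Proposition \ref{p-amplify}) is modelled on the iterations of \cite{Siu98,HM10,BP10}, with the $+$-stable sections of \cite{BMP} in place of vanishing theorems. The count of jets is in the spirit of the bounds on Cartier indices by the $F$-signature \cite{Mar22} and by the normalised volume \cite{XZ21}. The proof of semiampleness follows the plan of \cite{Kee99,Kee03,CT20}, with a new argument for the finiteness of the gluing relation. The mmp is deduced from finite generation as in \cite{CL13,KKL16}.

\section{Preliminaries}
We use the notation of \cite{HW23} for pairs and their singularities. Dimensions are absolute, and log resolutions are projective. Positivity is relative to the base at hand, and pullbacks are often omitted. Sections of $\OO(D)$ are regarded as rational functions, and $\fb|D|$ is the base ideal. For a valuation $w$ and a set $V$ of functions, $w(V)$ is the minimum of $w$ on $V$. A \emph{b-divisor} is a $\Q$-Cartier divisor on a normal projective birational model, taken up to pullback. If $V$ is a finite set or a finite module of functions, $\MM(V)$ is the free b-divisor with $w(\MM(V))=-w(V)$ for all $w$.

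We use the following results.

\begin{theorem}\label{t-quoted}\
\begin{enumerate}
\item \cite[Theorem 0.2, Lemma 1.4]{Kee99} A nef line bundle $P$ on a projective scheme over a field of characteristic $p$ is semiample if it is so on the union $\mathbb E(P)$ of the subvarieties on which it is not big. Its semiampleness may be checked after a finite universal homeomorphism.
\item \cite[Theorem 1.2]{Wit} A line bundle on a scheme $Y$, proper over an excellent base, is semiample if it is so on $Y_\Q$ and on every fibre of positive characteristic.
\item \cite[Theorem 6]{Kol12} A finite set-theoretic equivalence relation on a scheme of finite type over a field of characteristic $p$ has a geometric quotient. In particular, an affine scheme is finite over the spectrum of the ring of invariants.
\item \cite[Theorems 4.1, 6.5]{dJ96} A variety over a field or a complete DVR has a regular projective alteration on which the preimage of a given proper closed subset lies in a simple normal crossing (snc) divisor.
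\end{enumerate}
\end{theorem}

\subsection{Stable sections}
Let $T$ be the spectrum of a complete Noetherian local domain of residue characteristic $p$, with maximal ideal $\fm$. Let $Y$ be normal, integral and projective over $T$. For a $\Q$-Cartier divisor $M$, let $B^0(Y;M)$ be the module of rational sections of $\omega_Y$ which are traces of elements of $H^0(Y',K_{Y'}+\lceil M\rceil)$ for every finite normal cover $Y'\to Y$. By \cite[Corollary 4.13]{BMP} one may use all alterations instead. Hence $B^0(Y;M)$ is birationally invariant and makes sense for b-divisors. It has the following properties.
\begin{itemize}
\item[(B1)] It increases with $M$, and $fB^0(Y;M)=B^0(Y;M-\dv f)$.
\item[(B2)] If $\Omega\in B^0(Y;M)$, then $w(\Omega)+1+w(M)>0$ for every prime divisor $w$ over $Y$.
\item[(B3)] Let $S\subset Y$ be a prime divisor. Let $M$ be big and semiample with coefficient zero along $S$, and let $H\geq 0$ be a $\Q$-Cartier divisor containing $S$. Then every element of $B^0(S^\nu;M|_{S^\nu})$ is the residue of an element of $B^0(Y;M+H)$ with at most a simple pole along $S$.
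\end{itemize}
The first two are immediate. For (B3), pass to a model on which $M$ is defined and choose $K_Y$ with coefficient $-1$ along $S$. Choose a Cartier divisor $N$ not containing $S$ with $B=N-K_Y-S-M\geq0$. By \cite[Theorem 7.2]{BMP}, the adjoint module $B^0_S(Y,S+B;N)$ surjects onto $B^0(S^\nu;M|_{S^\nu})$. Its elements are traces of sections of $K_{Y'}+S'+M$, for one prime divisor $S'$ over $S$, and $S'\leq H$ on all sufficiently large covers.

\begin{lemma}\label{l-lift}
Let $V\subset Y$ be a subvariety, and let $H_1,\dots,H_c$ be effective Cartier divisors whose equations form a regular system of parameters of $\OO_{Y,V}$. Let $A$ be an ample $\Q$-divisor. Let $M$ be a semiample $\Q$-divisor on a model isomorphic to $Y$ at the generic point of $V$. If neither contains $V$, then for $0<\eta\ll1$ every element of $B^0(V^\nu;M+A)$ is the residue of an element of $B^0(Y;M+A+\eta\sum H_i)$.
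\end{lemma}
\begin{proof}
Let $V_j$ be the component of $H_1\cap\dots\cap H_j$ containing $V$. Lift from $V_j$ to $V_{j-1}$ by (B3), applied to the big and semiample divisor $M+A+\eta\sum_{i>j}H_i$ and to $H=\eta H_j$.
\end{proof}

\subsection{Flags}
Let $y_1,\dots,y_c$ be a regular system of parameters at a regular point, and let $\Theta$ be a $\Q$-divisor. Let $\nu_1$ be its coefficient along $\{y_1=0\}$. Restrict $\Theta-\nu_1\{y_1=0\}$ to $\{y_1=0\}$ and repeat. We call $\nu_1,\dots,\nu_c$ the \emph{flag coefficients} of $\Theta$. They are additive, and non-negative if $\Theta\geq0$.

\begin{defn}
An effective $\Q$-divisor on a regular scheme is \emph{flag-klt} if at every point, closed or not, its flag coefficients for some regular system of parameters are less than one. A pair $(X,\Delta)$ is \emph{resolvably klt} if the positive part of its crepant boundary on some regular projective birational model is flag-klt.
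\end{defn}

An snc divisor with coefficients in $[0,1)$ is flag-klt. Thus klt pairs with a log resolution are resolvably klt. The flag-klt property is preserved when we decrease the divisor or pull it back by a regular morphism. In characteristic zero it implies klt, by inversion of adjunction.

\begin{lemma}\label{l-perturb}
If $\Delta$ is flag-klt on a regular variety and $G\geq0$, then $\Delta+\epsilon G$ is flag-klt for $0<\epsilon\ll1$. Hence resolvably klt pairs remain so after adding a small effective $\Q$-Cartier divisor.
\end{lemma}
\begin{proof}
Parameters at a point $x$ extend to parameters at every point of a dense open subset of $\overline{\{x\}}$. After shrinking this subset, the flag coefficients of $\Delta$ and $G$ are those at $x$ followed by zeros. Conclude by Noetherian induction.
\end{proof}

\subsection{Arcs}
Sections \ref{s-ext}--\ref{s-semiample} mostly take place in the following situation.

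\begin{setting}\label{setting}
The ring $\Lambda$ is a complete DVR, of mixed or equal characteristic, with uniformiser $\varpi$. Its residue field $k$ is uncountable and algebraically closed of characteristic $p$. The pair $(X,\Delta)$ has dimension $d$, is flat over $\Lambda$, and is projective over the affine variety $Z=\Spec H^0(X,\OO_X)$. We fix $K_X=\dv\omega$, a big Cartier divisor $L$, and $r\in\Q_{>0}$ such that
\[
A=L/r-K_X-\Delta
\]
is ample. Put $R_n=H^0(X,nL)$ for $n\geq0$, $R_n=0$ for $n<0$, and $R=\bigoplus R_n$. We fix finitely many nonzero generators of each $R_0$-module $R_n$. The letter $z$ denotes a closed point of the special fibre of $Z$, and a hat denotes base change to $T=\Spec\widehat\OO_{Z,z}$. The scheme $\widehat X$ is normal and integral.
\end{setting}

For a valuation $w$ of an algebraic extension of $K(X)$ with a centre on $X$, set
\[
\sigma(w)=\inf_{n\geq1}w(R_n)/n .
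\]
Let $Y\to X$ be an alteration and $s\in H^0(Y,nL)$. The $i$-th coefficient of the characteristic polynomial of $s$ over $K(X)$ lies in $R_{in}$. Hence
\begin{equation}\label{e-integral}
s\text{ is integral over }R,\qquad\text{and}\qquad w(s)\geq n\sigma(w).
\end{equation}

An \emph{arc} is a $\Lambda$-morphism $\gamma$ from $\Spec\Lambda'$, where $\Lambda'\supset\Lambda$ is a finite extension of DVRs. We have $\Lambda'=\Lambda[\tau]$ for a uniformiser $\tau$, and we normalise $\ord_\gamma\tau=1$. On a flat variety, every closed point of the special fibre lies on an arc meeting a given dense open set. Consequently, inequalities between b-divisors and integral dependence of ideals near the special fibre can be tested on arcs.

Let $w=\ord_E$, where $E$ is a prime divisor lying over $z$ on a normal alteration $Y$ of $X$. Suppose given countably many nonzero rational functions on $Y$ or $\widehat X$, including $\varpi$. A very general closed point of $E$ is regular on $E$ and on $Y$, and lies on no other component of their divisors. A regular curve germ transversal to $E$ at this point is an arc $\gamma$ with $\ord_\gamma=w$ on all the given functions. We call it a \emph{generic arc} of $w$. We always include the generators of the $R_n$ among the functions. We may also require the generic point of $\gamma$ to lie in any given dense open subset of $Y$.

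\section{Extending sections}\label{s-ext}

\subsection{Extension from arcs}
The next lemma is a variant of the uniform global generation of asymptotic test ideals (cf.\ \cite{ELMNP,HLS24,Iwa26}).

\begin{lemma}\label{l-arc}
Let $Y$ be a regular variety, flat over $\Lambda$ and projective over $Z$. There is a very ample divisor $H$ such that
\[
\ord_\gamma\fb|D+H|\leq\tfrac1j\ord_\gamma\fb|jD|
\]
for all Cartier divisors $D$, all arcs $\gamma$ on $Y$, and all $j\geq1$.
\end{lemma}
\begin{proof}
Fix an immersion $Y\subset\PP^N_\Lambda$ with hyperplane class $A_1$, and let $c=\dim Y$. Let $u$ be the coordinate on $\PP^1$, and let $\Gamma\simeq\Spec\Lambda'$ be the image of $(\gamma,u=\tau)$ in $Y\times\PP^1$. At its closed point $y$, the ideal of $\Gamma$ is generated by the minimal polynomial of $\tau$ and by elements $x_i-g_i(u)$. Here the $x_i$ are affine coordinates on $\PP^N_\Lambda$ and $g_i\in\Lambda[u]$. As $\Gamma$ is regular, $c$ of these elements suffice. They define divisors $H_1,\dots,H_c$ of class $A_1\boxtimes\OO(e)$ for some $e$.

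Complete $Z$ at the image of $y$, which does not change base ideals, and keep the component containing $y$. We may assume that $b=\frac1j\ord_\gamma\fb|jD|$ is finite. Choose $B$ with $jB\in|jD|$ and $\ord_\gamma B=b$. Choose $D$ and $A'\sim A_1\boxtimes\OO(1)$ in their linear equivalence classes so that they miss $y$. Then $A'+D-B$ is ample. By (B3) for the closed point of $\Gamma$ and by (B1), the module $B^0(\Gamma;-B)$ contains a form of order $\lfloor b\rfloor$. Lemma \ref{l-lift} lifts it to a section of $K_{Y\times\PP^1}+\sum H_i+A'+D$, whose order along $\Gamma$ is $\lfloor b\rfloor$. Expanding this section in $u$, we find that
\[
\ord_\gamma\fb|D+K_Y+(c+1)A_1|\leq b .
\]
So $H=K_Y+mA_1$ works for $m\gg0$.
\end{proof}

\begin{corollary}\label{c-uniform}
After replacing $L$ and $r$ by a common multiple, there is an effective Cartier divisor $G$ on $X$ such that, near the special fibre,
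\[
\tfrac mn\MM(R_n)\leq\MM(R_m)+G\qquad\text{for all }m,n\geq1.
\]
\end{corollary}
\begin{proof}
Let $Y\to X$ be a regular alteration, and let $e$ be the factorial of its degree. Write $m_0L\sim H+G'$ on $Y$, with $H$ as in Lemma \ref{l-arc} and $G'\geq0$. Fix an arc $\gamma$ on $Y$, and let $\beta_X(n)$ and $\beta_Y(n)$ be the orders along it of $\fb|nL|$ on $X$ and on $Y$. Lemma \ref{l-arc} with $D=(m-1)m_0L$ gives
\[
\beta_Y(mm_0)\leq mm_0\beta_X(n)/n+\ord_\gamma G'.
\]
Characteristic polynomials give $\beta_X(emm_0)\leq e\beta_Y(mm_0)$. Every arc of $X$ lifts to $Y$ after a finite extension. So we may replace $L$ by $em_0L$ and take any $G$ whose pullback is at least $eG'$.
\end{proof}

From now on $L$ and $G$ are as in Corollary \ref{c-uniform}.

\subsection{Persistent pairs}
The singularities of a pair enter our arguments only through the following property.

\begin{defn}\label{d-persistent}
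A pair $(Y,\Delta)$ projective over $T$, with $K_Y=\dv\omega$, is \emph{persistent} if the following holds for every effective Cartier divisor $G$. There are a rational $\epsilon>0$, a Cartier divisor $H$, an integer $l$, and finite sets $\fh_j\subset H^0(Y,H)\setminus\{0\}$ for $j\geq0$, such that $\fh_j\not\subset\fm^lH^0(Y,H)$ and
\[
\fh_{j+1}\,\omega\subset B^0\bigl(Y;\MM(\fh_j)-K_Y-\Delta-\epsilon G\bigr).
\]
\end{defn}
\noindent By (B1), the choice of $\omega$ is irrelevant. By Chevalley's lemma, $w(\fh_j)$ is bounded in $j$ for every discrete valuation $w$ centred over the closed point of $T$.

\begin{lemma}\label{l-flag}
If $Y$ is regular and $\Delta$ is flag-klt, then $(Y,\Delta)$ is persistent, with $\fh_j$ independent of $j$.
\end{lemma}
\begin{proof}
Let $x$ be a regular closed point of a normal integral projective $T$-scheme $W$. Let $\Theta$ be $\Q$-Cartier, effective near $x$, with flag coefficients $\nu_i<1$ for parameters $y_1,\dots,y_c$. We claim that $B^0(W;H'-\Theta)$ contains a generator of $\omega_{W,x}$, for some Cartier divisor $H'$ missing $x$.

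This is clear if $c=0$. Otherwise let $W_1\geq0$ be a Cartier divisor equal to $\{y_1=0\}$ near $x$, and let $S$ be its component through $x$. Put $\Theta'=\Theta-\nu_1W_1$. By induction and (B1), there is a Cartier divisor $H''$ missing $x$ such that $H''-\Theta'$ is ample and $B^0(S^\nu;H''-\Theta')$ contains a generator at $x$. By (B3), it lifts to some $\Omega\in B^0(W;H''-\Theta'+(1-\nu_1)W_1)$. By (B2), $S$ is the only pole of $\Omega$ near $x$. So $y_1\Omega$ is a generator, and the claim holds with $H'=H''+W_1-\dv y_1$.

Apply the claim to $\Theta=\Delta+\epsilon_xG$ with $\epsilon_x$ small. For each closed point $x\in Y$ we get a Cartier divisor $H_x$ and a section $h_x$ of it, not vanishing at $x$, with $h_x\omega\in B^0(Y;H_x-K_Y-\Delta-\epsilon_xG)$. Finitely many $h_x$ have no common zero. Choose $H$ such that the corresponding divisors $H-H_x$ are free, and let $\fh$ consist of the products of these $h_x$ with generators of $H^0(Y,H-H_x)$. Then $\MM(\fh)=H$, and we take $\fh_j=\fh$ and $\epsilon=\min\epsilon_x$.
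\end{proof}

\begin{lemma}\label{l-adjunction}
Let $(Y,S+B)$ be a pair projective over $T$, with $S$ reduced and $\Q$-Cartier and with $-(K_Y+S+B)$ ample. Let $S_1$ be a component of $S$ not contained in $B$, such that the pair induced on $S_1^\nu$ is klt and admits a log resolution. Then $(Y,(1-\delta)S+B)$ is persistent for every rational $0<\delta\leq1$.
\end{lemma}
\begin{proof}
Choose $\omega$ with a simple pole along $S_1$, and let $\omega_1$ be its residue. Write $G=aS+G'$, where $G'$ does not contain $S_1$. Put $N=-(K_Y+S+B+\epsilon G')$. By Lemma \ref{l-flag} on the log resolution, there is a finite set $\fh$ of functions on $S_1$ with $\fh\omega_1\subset B^0(S_1^\nu;\MM(\fh)+N)$ for all small $\epsilon$. We may assume that $N$ is ample and $\epsilon a<\delta$.

Let $\fh_0$ be a lift of $\fh$ to $\OO_{Y,S_1}$. Choose $H$ not containing $S_1$ with $\fh_0\subset H^0(Y,H)$. Given a lift $\fh_j\subset H^0(Y,H)$, property (B3) provides a lift $\fh_{j+1}$ of $\fh$ with
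\[
\fh_{j+1}\omega\subset B^0\bigl(Y;\MM(\fh_j)+N+(\delta-\epsilon a)S\bigr).
\]
This is the required inclusion, and (B2) gives $\fh_{j+1}\subset H^0(Y,H)$. All the $\fh_j$ restrict to $\fh$, so Krull's intersection theorem provides $l$.
\end{proof}

\subsection{Amplifying multiplicities}
In Setting \ref{setting}, we call $z$ \emph{persistent} if $(\widehat X,\Delta)$ is. For such a $z$, fix $\epsilon$, $H$ and $\fh_j$ for the divisor $G$ of Corollary \ref{c-uniform}. Fix also a nonzero $g\in H^0(\widehat X,n_0L-H)$ for some $n_0$. Generic arcs will be generic for $g$ and for the elements of all the $\fh_j$.

Let $i_1,\dots,i_c$ be integers, not all zero, and write $i(\alpha)=\sum\alpha_li_l$ for $\alpha\in\mathbb N^c$. Let $\PP$ be the projective completion of the vector bundle
\[
\mathcal N=\Spec_{\widehat X}\bigoplus_{\alpha\in\mathbb N^c}\OO(i(\alpha)L)\,x^\alpha,
\qquad\text{and put}\qquad
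\RR_n=\bigoplus_{\alpha\in\mathbb N^c}\widehat R_{n+i(\alpha)}\,x^\alpha .
\]
For a prime divisor $w$ over $\PP$, let $a(w)=1+w(\Omega)$, where $\Omega=\omega\wedge\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_c}{x_c}$.

\begin{proposition}\label{p-amplify}
Let $z$ be persistent, let $v$ be a prime divisor over $\PP$, and let $\lambda\in\Q$. Put $v_n=v+n\lambda$ on $\RR_n$, and assume that $v_n\geq0$ on $\widehat R_n$. Let $q$ satisfy
\[
\epsilon q\geq a(v)+v(A)-\lambda/r+3 .
\]
Suppose that, for some $m\geq1$, there is a finite set $\mathcal G\subset\RR_m$ with $v_m(\mathcal G)\geq q$ whose constant terms generate $\widehat R_m$.

Then there is $\delta>0$ with the following property. For every generic arc $\gamma$ of a divisor $w$ over $z$, there are $F_n\in\RR_n$ for $n\gg0$ with
\[
v_n(F_n)\geq\lfloor\delta n\rfloor\qquad\text{and}\qquad\ord_\gamma F_n(0)=n\sigma(w)+o(n).
\]
\end{proposition}
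\begin{proof}
Put $\delta=(\epsilon m+1/r)^{-1}$. Fix $n\gg0$ and a nonzero $f\in H^0(\widehat X,nL-H)$. We show by induction on $j\leq\delta n$ that each element of $f\fh_j$ is the constant term of some $F\in\RR_n$ with $v_n(F)\geq j$. This suffices: take for $f$ the product of $g$ with a generator of $R_{n-n_0}$ of least value under $w$, and recall that $w(\fh_j)$ is bounded.

For $j=0$ use constant polynomials. Let $\mathcal F$ be a set of such polynomials for $f\fh_j$. Put
\[
\theta=1-\frac1{\delta n},\qquad M=\theta\,\MM(\mathcal F)+\epsilon\,\MM(\mathcal G).
\]
Note that $\theta n+\epsilon m=n-1/r$. Let $M_1=\MM(f\fh_j)$, so that $M_1\leq\MM(R_n)\leq nL$. By Corollary \ref{c-uniform},
\[
(1-\theta)M_1=\epsilon\tfrac mnM_1+\tfrac1{rn}M_1\leq\epsilon\MM(R_m)+\epsilon G+L/r .
\]
On the zero section $\widehat X\subset\PP$ we therefore have
\[
M+A=\theta M_1+\epsilon\MM(R_m)+A\geq M_1-K_X-\Delta-\epsilon G .
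\]
By persistence and (B1), $fh\omega\in B^0(\widehat X;M+A)$ for every $h\in\fh_{j+1}$.

Let $H_1,\dots,H_c$ be the coordinate hyperplanes of $\PP$, and let $H_0$ be the hyperplane at infinity. For small $\eta>0$ the divisor $A+\eta H_0$ is ample. By Lemma \ref{l-lift}, $fh\omega$ is the residue of some $F\Omega\in B^0(\PP;M+A+\eta\sum_{l\geq0}H_l)$. By (B2), every prime divisor $w'$ over $\PP$ satisfies
\begin{equation}\label{e-estimate}
w'(F)>\theta w'(\mathcal F)+\epsilon w'(\mathcal G)-w'(A)-a(w')-\eta\,w'\bigl(\textstyle\sum H_l\bigr).
\end{equation}
We apply this four times, using $\dv\Omega=K_X-\sum_{l\geq0}H_l$ and taking $\eta$ small.
\begin{itemize}
\item For horizontal divisors of $\mathcal N$ it gives $w'(F)\geq0$. So $F$ is a polynomial in $x$, and $F(0)=fh$.
\item Let $w'$ be the preimage of a prime divisor of $\widehat X$. Then $w'(\mathcal F)\geq-nw'(L)$ and $w'(\mathcal G)\geq-mw'(L)$, so $w'(F)>-nw'(L)+w'(\Delta)-1$. Thus $F\in H^0(\mathcal N,nL)$.
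\item The monomial valuation with $w'(x_l)=i_l$, trivial on $K(\widehat X)$, is proportional to a divisor with $a=0$. It gives $w'(F)\geq-n$. Hence $F\in\RR_n$.
\item For $w'=v$ we get
\[
v_n(F)>\theta j+\epsilon q+\lambda/r-v(A)-a(v)-1\geq\theta j+2\geq j+1 .
\]
\end{itemize}
This completes the induction.
\end{proof}

\section{Zariski decompositions}\label{s-zariski}
We remain in Setting \ref{setting}. The goal of this section is the following result.

\begin{theorem}\label{t-zariski}
Let $z$ be persistent. After shrinking $Z$ around $z$, there are a regular alteration $Y\to X$ and a Cartier divisor $P\leq L$ on $Y$ such that $R_n\subset H^0(Y,nP)$ for all $n$ and $P|_{Y_z}$ is nef.
\end{theorem}

Let $K=K(X)$. All alterations are taken inside a fixed algebraic closure $\overline K$. Let $\mathcal W_0$ be the set of $\Q$-valued valuations of $\overline K$ which, on some alteration, are proportional to a prime divisor lying over $z$.

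A \emph{chart} consists of an affine open subset $U$ of a regular alteration, and a surjection $S\to\OO(U)$. Here $S$ is obtained from $\Lambda[y_0,\dots,y_d]$ by inverting one element, and the images of $y_1,\dots,y_d$ are required to be nonzero. Put $S_*=S[1/y_1\cdots y_d]$. A \emph{term} is the product of a unit of $S$ and a Laurent monomial in $y_1,\dots,y_d$. For $w\in\mathcal W_0$ centred on $U$, let $S_w^{>b}\subset S_*$ be the $S$-module generated by the terms whose images have value greater than $b$.

\begin{lemma}\label{l-charts}
Let $(U,S)$ be a chart and let $C\subset K(U)^*$ be finite. There are finitely many charts $(U',S')$, with compatible maps $U'\to U$ and $S\to S'$, such that:
\begin{enumerate}
\item every $w\in\mathcal W_0$ centred on $U$ is centred on some $U'$;
\item $y_1,\dots,y_d$ map to terms, and each element of $C$ is the image of a term.
\end{enumerate}
Likewise, finitely many charts contain the centres of all $w\in\mathcal W_0$.
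\end{lemma}
\begin{proof}
Take a regular alteration $Y'$ on which the divisors of $y_1,\dots,y_d$ and of the elements of $C$ lie in an snc divisor. At a closed point $y'$ over $U_z$, choose parameters $y_1',\dots,y'_d$ adapted to this divisor. The map $\Lambda[y'_1,\dots,y'_d]\to\OO_{Y',y'}$ is unramified. By \cite[Tag 0395]{Stacks}, $\OO_{Y',y'}$ is a quotient of a local ring of $\Lambda[y'_0,\dots,y'_d]$. Our functions are monomials times units in $\OO_{Y',y'}$, and units lift to units. Send $y_1,\dots,y_d$ to such lifts and $y_0$ to any lift. Now spread out and use quasi-compactness. The last assertion is proved in the same way.
\end{proof}

\begin{proposition}\label{p-list}
Let $z$ be persistent. There is a finite set $\Phi\subset\overline K^*$ such that every $w\in\mathcal W_0$ satisfies $\sigma(w)=w(\phi)$ for some $\phi\in\Phi$.
\end{proposition}
\begin{proof}
Call a subset of $\mathcal W_0$ \emph{large} if no finite $\Phi$ works for it. If a finite union of sets is large, then so is one of them. Suppose that $\mathcal W_0$ is large. Fix $q$ with $\epsilon q\geq d+5$, and write $\mu=2\sigma$.

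For a chart $(U,S)$, let $\fq$ be the kernel of the map $K\otimes_\Lambda S_*[t]\to K(U)$ with $t\mapsto1$. It is a maximal ideal of a localisation of $K[y_0,\dots,y_d,t]$. So $\rho_j=\dim_{K(U)}\fq^j/\fq^{j+1}$ does not depend on the chart.

\emph{Step 1: elimination.} For $j=0,\dots,q$ we construct:
\begin{itemize}
\item a chart $(U,S)$ and a large set $\mathcal W$ of valuations centred on $U$;
\item a finite set $I$ of more than $\rho_j+\dots+\rho_{q-1}$ positive integers;
\item for each $m\in I$ and each chosen generator $f$ of $R_{2m}$, an element $F_f\in\fq^j$ with
\begin{equation}\label{e-initial}
F_f\in ft^m+\sum_{i\geq0}R_{2i}t^i\otimes S_w^{>(m-i)\mu(w)}\qquad\text{for all }w\in\mathcal W.
\end{equation}
\end{itemize}
We write $m_f=m$. For $j=0$ take $F_f=ft^m$.

Given the data for $j<q$, let $e_f$ be the class of $F_f$ in $\fq^j/\fq^{j+1}$. For $w\in\mathcal W$, choose among the $e_f$ a basis $\{e_h\}_{h\in\mathcal B}$ of their span which minimises
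\[
w(\det\mathcal B)-\sum_{h\in\mathcal B}m_h\mu(w).
\]
Shrinking $\mathcal W$, we may assume that $\mathcal B$ does not depend on $w$. Write $e_f=\sum_{h\in\mathcal B}c_{fh}e_h$. By minimality and Cramer's rule,
\[
w(c_{fh})\geq(m_f-m_h)\mu(w).
\]
Remove from $I$ the integers $m_h$ with $h\in\mathcal B$; there are at most $\rho_j$ of them. For the remaining $f$ we have $m_f\neq m_h$. Equality would then mean that $\sigma(w)$ is the value of a fixed root of $c_{fh}^{\pm1}$. So the inequalities are all strict on a large subset of $\mathcal W$. By Lemma \ref{l-charts}, after changing the chart and shrinking $\mathcal W$ again, the nonzero $c_{fh}$ lift to terms $\tilde c_{fh}$. The elements $F_f-\sum_h\tilde c_{fh}F_h$ lie in $\fq^{j+1}$ and satisfy \eqref{e-initial}.

\emph{Step 2: specialisation to an arc.} Take $j=q$, $m\in I$ and $w\in\mathcal W$. Rescale $w$ so that it is a prime divisor on an alteration of $U$, and write $\sigma,\mu$ for $\sigma(w),\mu(w)$. Over a dense open subset of $U$, the $F_f$ lie in the $q$-th power of the ideal of the graph $U\to X\times\Spec S[t]$. Choose a generic arc $\gamma$ of $w$, generic also for $y_1,\dots,y_d$, with generic point in this subset. We also require its generic point to map to a regular point of $X$ outside the supports of $K_X$, $\Delta$ and $L$.

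Lift $S\to\Lambda'$ to $S\to\Lambda[u]_{(\varpi,u)}$, where $u\mapsto\tau$, sending $y_i$ to $u^{w(y_i)}$ times a unit for $i\geq1$. Apply this map to $t^{-m}F_f$, and clear denominators by a polynomial in $u$ with constant term one. By \eqref{e-initial} we obtain Laurent polynomials
\begin{equation}\label{e-laurent}
f+\sum_{a+l\mu>0}f_{a,l}\,u^at^l,\qquad f_{a,l}\in R_{2m+2l}.
\end{equation}
They have multiplicity at least $q$ at the point given by $u=\tau$, $t=1$ and the generic point of $\gamma$.

Choose integers $e\gg0$ and $b$ with $|e\mu-b|<1$, and substitute
\[
u=(x_1x_2)^e,\qquad t=x_1^{b+1}x_2^{b-1}.
\]
Then $u^at^l=x_1^{ea+bl+l}x_2^{ea+bl-l}$. Both exponents are at least $e(a+l\mu)-2|l|$, which is positive for the finitely many terms in \eqref{e-laurent}. So we get a set $\mathcal G\subset\RR_{2m}$, for $(i_1,i_2)=(1,-1)$, whose constant terms generate $\widehat R_{2m}$.

Let $(\xi_1,\xi_2)$ be a solution of $u=\tau$, $t=1$ in a finite extension of the fraction field of $\Lambda'$. Then $\ord\xi_1=(1-b)/2e$ and $\ord\xi_2=(1+b)/2e$, so
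\[
\beta=\min(\ord\xi_1+\sigma,\ \ord\xi_2-\sigma)>0 .
\]
Together with $\gamma$, this solution defines a regular point of $\mathcal N$. Let $v$ be the multiplicity at this point. Then $v(\mathcal G)\geq q$, $v(A)=0$ and $a(v)\leq d+2$. Proposition \ref{p-amplify} with $\lambda=0$ gives $F_n=\sum f_\alpha x^\alpha\in\RR_n$ with $v(F_n)\geq\lfloor\delta n\rfloor$ and $\ord_\gamma f_0=n\sigma+o(n)$.

\emph{Step 3: the contradiction.} The polynomial $Q(s)=\sum f_\alpha(\gamma)\xi^\alpha s^{|\alpha|}$ factors as $(1-s)^{\lfloor\delta n\rfloor}Q_1(s)$. Consider the Gauss valuation with $\ord s=-\beta$. Since $\ord_\gamma f_\alpha\geq(n+\alpha_1-\alpha_2)\sigma$, we have $\ord Q\geq n\sigma$. As $\ord(1-s)=-\beta$, it follows that
\[
\ord_\gamma f_0=\ord Q_1(0)\geq\ord Q_1\geq n\sigma+\beta\lfloor\delta n\rfloor .
\]
This is impossible for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-zariski}]
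Choose a regular alteration $Y$ on which the elements of $\Phi$ are defined and their ratios are morphisms to $\PP^1$. We arrange that one snc divisor contains $L$, the divisors of the elements of $\Phi$, and the divisor of one nonzero element of $R_1$. Put
\[
P=-\sum_E\sigma(\ord_E)\,E .
\]
This $\mathbb R$-divisor is supported on the snc divisor. Moreover, $P\leq L$ and $R_n\subset H^0(Y,nP)$.

Let $y\in Y_z$ be a closed point. For $a\in\mathbb R^d_{\geq0}$, let $w_a$ be the monomial valuation with weights $a$ in parameters at $y$ adapted to the snc divisor. The function $a\mapsto\sigma(w_a)$ is an infimum of continuous concave functions. Hence it is continuous on the open orthant and along every closed segment. At rational points of the open orthant, it agrees with one of the linear functions $w_a(\phi)$, by Proposition \ref{p-list}. Any two of these are equal everywhere or nowhere on the open orthant, because $\phi/\phi'$ or its inverse is regular at $y$. Thus $\sigma(w_a)=w_a(\phi)$ for a single $\phi$ and all $a$.

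It follows that $P=-\dv\phi$ near $y$. So $P$ is Cartier after shrinking $Z$. It also follows that $\sigma(\ord_y)=-\ord_yP$. For a generic arc $\gamma$ of $\ord_y$, this gives $\ord_\gamma\fb|jP|=o(j)$. By Lemma \ref{l-arc}, $y$ is not a base point of $|nP+H|$ for any $n$. Hence $P|_{Y_z}$ is nef.
\end{proof}

The divisor $P$ is big. Suppose that it is nef over a closed point $z'$ of the special fibre. Then $P$ is, near $z'$, the sum of an ample divisor and an arbitrarily small multiple of a fixed effective divisor. With \eqref{e-integral}, this gives
\begin{equation}\label{e-sigma}
\sigma(w)=-w(P)\qquad\text{for all $w$ centred over }\Spec\OO_{Z,z'}.
\end{equation}

\section{Semiampleness}\label{s-semiample}
For a line bundle $P$ on a scheme $W$, put $\VV=\Spec_W\bigoplus_{n\geq0}P^nt^n$. Let $\PP_W$ be the $\PP^1$-bundle compactifying it, and let $\Sigma=\PP_W\setminus\VV$. Sections of $n\Sigma$ are polynomials in $t$ of degree at most $n$. Their restriction to $\Sigma\simeq W$ is the coefficient of $t^n$. If $P$ is nef, then so is $\Sigma$.

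\begin{defn}
Let $W$ be a projective $k$-scheme. We say that $P$ satisfies \emph{condition} (M) if the following holds for every closed point $y\in\VV$. There are an integer $l>0$, a line bundle $H$ on $\PP_W$, and linear systems in $|nl\Sigma+H|$ for $n=1,2,4,\dots$, whose base ideals $\fa_n$ satisfy:
\begin{enumerate}
\item $\fa_n\subset\fm_y^n$, and $\fa_n$ has no zeros on $\Sigma$;
\item for every algebraically closed real-valued field $F$ over the trivially valued field $k$, the limit $\psi=\lim\frac1n\ord\fa_n\colon\PP_W(F)\to[0,\infty]$ exists and is lower semicontinuous.
\end{enumerate}
\end{defn}
\noindent Multiplying by a free linear system, we may take $H$ ample. The condition is preserved by pullback along any morphism of projective $k$-schemes.

\begin{proposition}\label{p-M}
Let $Y$ and $P$ be as in Theorem \ref{t-zariski}. Let $z$ now be any persistent point such that $P|_{Y_z}$ is nef. Then $P|_{Y_z}$ satisfies condition {\rm(M)}.
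\end{proposition}
\begin{proof}
Form $\VV\subset\PP_Y$ over all of $Y$, and let $y\in\VV$ be a closed point over $z$. The restriction of $\ord_y$ to $K(t)$ is a positive integral multiple of a prime divisor $v$ lying over $z$. We apply Proposition \ref{p-amplify} with $c=1$, $x_1=1/t$, $i_1=-1$ and $\lambda=v(t)$. Here $t^n\RR_n=\bigoplus_{i\leq n}\widehat R_it^i$ and $v_n(F)=v(t^nF)$. For any $q$, the quotient of $\bigoplus R_it^i$ by $\{v\geq q\}$ has finite length. So for some $m$, every element of $R_mt^m$ is congruent to one of lower degree. This provides $\mathcal G$, and hence $\delta$.

Let $E$ be the exceptional divisor of the blow-up $\PP'$ of $\PP_Y$ at $y$. Fix an integer $l\geq1/\delta$ and put $D=l\Sigma-E$. Let $x\in\Sigma_z$ be a closed point, and let $\gamma$ be a generic arc of $\ord_x$ on $\Sigma\simeq Y$. The polynomial $t^{jl}F_{jl}$ is a section of $jD$ over the completion. By \eqref{e-sigma}, its order along $\gamma$ is $o(j)$. Let $H'$ be given by Lemma \ref{l-arc} for $\PP'$. Then $x$ is not a base point of $|nD+H'|$ for any $n$.

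Put $\fb_n=\fb|nD+2H'|$, and write $2H'=H-bE$ with $H$ pulled back from $\PP_Y$ and $b>0$. Regard $|nD+2H'|$ as a subsystem of $|nl\Sigma+H|$, with base ideal $\fa_n$. Its restriction to the fibre over $z$ satisfies (1). By Lemma \ref{l-arc} with $j=2$, the ideal $\fb_{2n}$ is integral over $\fb_n^2$ near the special fibre. Away from the constant point $y$, the functions $\frac1n\ord\fb_n$ are therefore continuous and increase with $n$. Thus $\psi=\ord\fm_y+\lim\frac1n\ord\fb_n$ exists and is lower semicontinuous there. The same holds at $y$, because $\psi\geq\ord\fm_y$.
\end{proof}

\begin{theorem}\label{t-criterion}
Let $k$ be an uncountable algebraically closed field of characteristic $p$. A nef line bundle $P$ on a projective $k$-scheme $W$ which satisfies condition {\rm(M)} is semiample.
\end{theorem}
\begin{proof}
We start with two observations. Let $N$ be a nef divisor on an $s$-dimensional projective variety. Let $y_i$ be isolated zeros of the base ideal $\fa$ of a subsystem of $|N|$. Then the Hilbert--Samuel multiplicities satisfy
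\begin{equation}\label{e-bezout}
\textstyle\sum_ie(\fa,y_i)\leq N^s .
\end{equation}
Indeed, blow up the part of $\fa$ supported at the $y_i$. Then $N$ minus the exceptional divisor is nef, and its top self-intersection is the difference of the two sides.

Next, suppose that $F$ is non-trivially valued. Let $C\subset\VV_F$ be a complete integral curve all of whose $F$-points specialise into $\VV$. Then \emph{$\psi$ is constant on $C(F)$}. Indeed, $\Sigma$ is trivial on $\VV$, so all our sections restrict to the finite-dimensional space $H^0(C,H)$. Let $x,x'\in C(F)$ and $b<\psi(x)$. The open set $\{\psi>b\}\subset C(F)$ is infinite. So evaluation at finitely many of its points $x_i$ is injective on $H^0(C,H)$. Hence $\ord_{x'}\fa_n\geq\min_i\ord_{x_i}\fa_n-O(1)$, and $\psi(x')>b$.

We now use induction on $\dim W$, and we may assume that $W$ is reduced.

\emph{Step 1: $W$ is normal and irreducible.} If $P$ is big, apply induction and Theorem \ref{t-quoted}(1). Otherwise $\Sigma^{s}=0$, where $s=\dim W+1$. By \eqref{e-bezout}, a smooth point $y\in\VV$ is not an isolated zero of the corresponding $\fa_n$ for $n\gg0$. The zero locus of $\fa_n$ is complete and lies in $\VV$. So $y$ lies on a complete curve in $\VV$.

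As $k$ is uncountable, one family of such curves is dense in $\VV$. Cut down its base, flatten, alter the base, and normalise. We obtain an alteration $W'\to W$ and an equidimensional morphism $W'\to B$ with connected one-dimensional fibres, where $B$ is smooth and projective. The generic fibre maps to $\VV$, and not into the zero section. So $P^{-1}$ has a nonzero section on it, and the nef bundle $P$ is trivial there. By Zariski's lemma over the codimension one points of $B$, the bundle $P|_{W'}$ is $\Q$-linearly equivalent to the pullback of a $\Q$-divisor $P_B$. By induction, $P$ is semiample on a multisection. Semiampleness descends along alterations of normal varieties, by characteristic polynomials. Hence $P_B$, and then $P$, is semiample.

\emph{Step 2: the gluing relation.} Let $\VV^\nu$ be the normalisation of $\VV$, and put $\ZZ=\Spec H^0(\VV^\nu,\OO)$. By Step 1, $\ZZ$ is of finite type, and $\VV^\nu\to\ZZ$ is proper with connected fibres. Let $\mathcal E_1\subset\ZZ\times\ZZ$ be the image of $\VV^\nu\times_\VV\VV^\nu$, and let $\mathcal E_j$ be its $j$-fold composite. These closed sets increase with $j$ and are $\mathbb G_m$-stable. They are finite over both factors, being proper and affine over them.

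Suppose first that the sequence stabilises. It then defines a finite equivalence relation. By Theorem \ref{t-quoted}(3), $\OO(\ZZ)$ is finite over its graded ring of invariants. So the homogeneous invariants of positive degree are sections of powers of $P$ with no common zero on $W^\nu$. They are constant on the geometric fibres of $\VV^\nu\to\VV$, so suitable $p$-powers of them descend to $W$. Thus $P$ is semiample.

Suppose now that the sequence does not stabilise. The constructible sets $\mathrm{pr}_1(\mathcal E_{j+1}\setminus\mathcal E_j)$ are nonempty and decrease. Let $\ZZ_\infty$ be the stable value of their closures. It contains every geometric point with an infinite equivalence class. Let $S$ be a component of $\ZZ_\infty$ of maximal dimension $s$. Its geometric generic point has an infinite class. The members of this class are generic points of $s$-dimensional components of $\ZZ_\infty$. Hence, for one such component $S'$, there are infinitely many subvarieties $\Gamma\subset S\times S'$ which are finite and surjective over both factors, each a component of some $\mathcal E_j\cap(S\times S')$. In particular $s\geq1$, and each $\Gamma$ is $\mathbb G_m$-stable. Comparing Hilbert functions of graded coordinate rings, we see that $\deg(\Gamma/S)/\deg(\Gamma/S')$ does not depend on $\Gamma$.

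\emph{Step 3: there are only finitely many $\Gamma$.} Choose closed subvarieties $U,U'\subset\VV^\nu$ which map generically finitely onto $S,S'$. Let $U_\Gamma$ be a component of $U\times_S\Gamma\times_{S'}U'$ dominating $\Gamma$, with projections $\phi,\phi'$ to $U,U'$. The ratio $\kappa=\deg\phi/\deg\phi'$ does not depend on $\Gamma$.

Choose a very general closed point $y\in U$. The finite sets $O_\Gamma=\phi'(\phi^{-1}(y))$ are pairwise disjoint. The maps $\phi$, $\phi'$ and $U'\to S'$ are finite flat maps of smooth varieties over all the points involved. Take $\fa_n$ and $\psi$ for the image of $y$ in $\VV$.

Let $w$ be a divisorial valuation of $U_\Gamma$ centred at a point $x\in\phi^{-1}(y)$, extended to $F=\overline{k(U_\Gamma)}$. Through $\phi$ and $\phi'$ it gives two $F$-points of $\VV$. As $\Gamma\subset\mathcal E_j$, they are joined by a chain of complete curves coming from fibres of $\VV^\nu\to\ZZ$. All points of these curves specialise into $\VV$, by properness of this map and finiteness of $\mathcal E_1$. So $\psi$ takes the same value at both points, and
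\[
\lim\tfrac1nw(\phi'^{-1}\fa_n)\geq w(\fm_y).
\]
Apply this to the Rees valuations of $\fm_y\OO_{U_\Gamma,x}$. For $n\gg0$, we find that $\phi'^{-1}\fa_n$ is integral over $\fm_y^{n/2}\OO_{U_\Gamma,x}$. In particular, the points of $O_\Gamma$ are zeros of $\fa_n$ on $U'$. They are isolated zeros, because the zero locus is complete and so has finite image in $S'$. Therefore
\[
\deg\phi'\sum_{y'\in O_\Gamma}e(\fa_n\OO_{U'},y')\geq\Bigl(\frac n2\Bigr)^s\sum_{x\in\phi^{-1}(y)}e(\fm_y\OO_{U_\Gamma},x)=\Bigl(\frac n2\Bigr)^s\deg\phi .
\]
Sum over $g$ different $\Gamma$, apply \eqref{e-bezout} on the closure $\overline{U'}\subset\PP_{W^\nu}$, and let $n\to\infty$. We get $g\kappa\leq(2l)^s(\Sigma^s\cdot\overline{U'})$. This bounds $g$, a contradiction.
\end{proof}

\section{Finite generation and the Minimal Model Program}

\subsection{Finite generation}
We return to the base rings $\Lambda$ of the introduction.

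\begin{theorem}\label{t-main}
Let $(X,\Delta)$ be projective over an affine variety $Z$. Let $L$ be a big Cartier divisor such that $L/r-(K_X+\Delta)$ is ample for some rational $r>0$. Assume one of the following.
\begin{itemize}
\item[(a)] $X$ is regular and $\Delta$ is flag-klt.
\item[(b)] $\Delta=(1-\delta)S+B$ with $0<\delta\leq1$, in the situation of Theorem \ref{t-pl}.
\end{itemize}
Then $R=\bigoplus_{n\geq0}H^0(X,nL)$ is finitely generated.
\end{theorem}
\begin{proof}
We may replace $L$ by a multiple. If $X_\Q\neq\emptyset$, then $R\otimes\Q$ is finitely generated by \cite{BCHM}. On a suitable model of $X_\Q$, the divisor $L$ is the sum of the pullback of an ample divisor from its ample model and an effective divisor exceptional over that model. This spreads out over a dense open subset of $\Spec\Lambda$. So we may assume that $\Lambda$ is a DVR. If $X_\Q=\emptyset$, we may assume that $\Lambda$ is a perfect field.

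We now make a faithfully flat regular base change to a complete DVR as in Setting \ref{setting}; in the field case we take $k[[\varpi]]$. We pass to a connected component of $X$ and take the Stein factorisation. In case (a), every $z$ is persistent by Lemma \ref{l-flag}. In case (b), $z$ is persistent by Lemma \ref{l-adjunction} if $X_z$ meets $S$. Otherwise $X\to Z$ is an isomorphism near $z$, since $-S$ is ample.

It suffices to treat a neighbourhood of each persistent $z$. Take $Y$ and $P$ from Theorem \ref{t-zariski}. Let $\zeta$ be a generisation of $z$ in the special fibre, and let $z'$ be a very general closed point of $\overline{\{\zeta\}}$. Since ampleness is open, $P|_{Y_{z'}}$ is nef. If $z'$ is persistent, then $P|_{Y_{z'}}$ is semiample by Proposition \ref{p-M} and Theorem \ref{t-criterion}. If not, then $P=L$ is free near $Y_{z'}$. On $\overline{\{\zeta\}}$, the direct images of all the $nP$ commute with base change at $z'$. So $P|_{Y_\zeta}$ is semiample.

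In mixed characteristic, $R\otimes\Q$ is finitely generated. By \eqref{e-sigma}, some $R_n$ therefore generates $nP$ over the characteristic zero points of $\Spec\OO_{Z,z}$. By Theorem \ref{t-quoted}(2), $P$ is semiample over a neighbourhood of $z$. There, $\bigoplus H^0(Y,nP)$ is finitely generated, contains $R$, and is integral over $R$ by \eqref{e-integral}. The Artin--Tate lemma concludes the proof in this case.

In the field case we need only treat the section ring of $L$ on the special fibre $X_k$. By Theorem \ref{t-quoted}(2), $P|_{Y_k}$ is semiample near $z$. Let $V$ be the normalisation of a component of $Y_k$ dominating $X_k$. As $L$ comes from $X_k$, this component occurs in neither $L$ nor $P$, and
\[
H^0(X_k,nL)\subset H^0(V,nP)\subset H^0(V,nL).
\]
We conclude as before, using the alteration $V\to X_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-pl}]
Apply Theorem \ref{t-main}(b) with $\delta$ small and $r$ large. For the last assertion, recall that three-dimensional pairs have projective log resolutions (see \cite{CP19,CJS20,KW}).
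\end{proof}

\begin{proof}[Proof of Theorem \ref{t-fg}]
We prove the theorem for all resolvably klt pairs, and we may assume that $Z$ is affine. Pass to the regular model, with the positive part of the crepant boundary. The pullbacks of the $A_i$ become ample after subtracting a small effective divisor. So, by Lemma \ref{l-perturb}, we may assume that $X$ is regular and $\Delta$ is flag-klt. We may also assume that $D_i=r(K_X+\Delta+A_i)$ for a single $r$, and that some $D_i$ is ample.

As in \cite{BCHM}, consider $\PP=\PP(\bigoplus\OO_X(D_i))$, with tautological class $\xi$ and toric boundary $\Theta$. Our algebra is the section ring of the big divisor $\xi$. We have $K_\PP+\Theta\sim K_X$, and $\xi/r-(K_X+\Delta)$ is ample. Hence $\xi/r-(K_\PP+(1-\delta)\Theta+\Delta)$ is ample for small $\delta>0$. The divisor $(1-\delta)\Theta+\Delta$ is flag-klt: list parameters of the base first and parameters of the fibre after them. Theorem \ref{t-main}(a) applies.

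If $K_X+\Delta\sim_\Q A+E$ with $A$ ample and $E\geq0$, then
\begin{equation}\label{e-big}
(1+\delta)(K_X+\Delta)\sim_\Q K_X+(\Delta+\delta E)+\delta A .
\end{equation}
By Lemma \ref{l-perturb}, the first assertion applies for small $\delta$. Over the base of a flipping contraction every divisor is big, so flips exist.
\end{proof}

\subsection{Running the mmp}
Call an open subset of $N^1(X/Z)_{\mathbb R}$ \emph{good} if every finite set of $\Q$-Cartier divisors with classes in it has a finitely generated multisection ring. If $(X,\Delta)$ is resolvably klt, we have shown that the convex cone
\[
\mathcal U(\Delta)=\mathbb R_{>0}(K_X+\Delta)+\mathrm{Amp}(X/Z)
\]
is good. It contains the ample cone.

We recall the standard consequences of finite generation (cf.\ \cite{ELMNP,CL13,KKL16}). Consider a finitely generated multisection ring over a rational polyhedral cone. The asymptotic order of vanishing $o_v(D)$ along a valuation $v$ is the value of a linear program in the generators. So all the $o_v$ are linear on the cones of one finite rational fan, whose support is spanned by the degrees of the generators. Moreover, $\Proj R(D)$ is constant on the relative interior of each cone. A rational $D$ is semiample exactly when all $o_v(D)$ vanish. The set where they all vanish is a union of cones of the fan, consists of nef divisors, and contains the ample ones. Hence:
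\begin{equation}\label{e-nef}
\parbox{0.85\textwidth}{\emph{Inside a good set, the nef cone is locally rational polyhedral and nef $\Q$-divisors are semiample.}}
\end{equation}

\begin{proposition}\label{p-scaling}
Let $X$ be $\Q$-factorial, and let $\mathcal U$ be a good convex cone containing the ample cone. Let $D$ and $H$ be $\Q$-divisors with $H$ ample, and put $D_t=tD+(1-t)H$. Suppose that $D_{t_0}\in\mathcal U$ for a rational $t_0\in(0,1]$. After an arbitrarily small perturbation of $H$, there is a finite sequence of $D$-negative flips and divisorial contractions which ends with a Mori fibre space for $D$ or with a model on which $D_{t_0}$ is semiample.
\end{proposition}
\begin{proof}
Let $\phi\colon X\dashrightarrow X'$ be a sequence of such steps, initially empty. Assume that, for some $t<t_0$, all its steps are $D_t$-negative and $\phi_*D_t$ is ample. These conditions are open in $H$. Let $t'\leq t_0$ be maximal with $\phi_*D_{t'}$ nef. The steps are negative for all divisors numerically close to $D_{t'}$, so they preserve the sections of these divisors. Thus $\phi_*D_{t'}$ has a good neighbourhood, and \eqref{e-nef} applies. If $t'=t_0$, we stop.

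Otherwise, after perturbing $H$, the class $\phi_*D_{t'}$ lies in the interior of a facet of the nef cone. The nearby $\Q$-divisors in this facet are semiample. They define the contraction $X'\to W$ of a $D$-negative extremal ray. They span the divisors which are trivial on the ray, so these descend to $W$. If the contraction is not birational, we stop. If it is divisorial, then $W$ is $\Q$-factorial. If it is small, take one of these divisors $N$, ample on $W$. The ring of the two divisors $N$ and $N+\eta\phi_*D$ is finitely generated for small $\eta>0$. Inverting sections of $N$ shows that the algebra of $\phi_*D$ over $W$ is finitely generated, so the flip exists. In both birational cases, the new model satisfies our assumptions for $t$ slightly larger than $t'$.

Each model in the sequence is $\Proj R(D')$ for all $D'$ numerically close to some $D_t$. Fix a rational polyhedral cone of divisors whose image in $\mathcal U\cup\{0\}$ is a neighbourhood of the segment $[H,D_{t_0}]$. Only finitely many such models occur for it. By the negativity lemma no model is repeated, so the process stops.
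\end{proof}

\begin{proof}[Proof of Theorem \ref{t-mmp} and Corollary \ref{c-semistable}]
Take $D=K_X+\Delta$. If $D$ is big, then $D\in\mathcal U(\Delta+\delta E)$ by \eqref{e-big}. If $\Delta\sim_\Q A+E$ is big, then $D\in\mathcal U((1-\delta)\Delta+\delta E)$. For small $\delta$ these cones are good by Lemma \ref{l-perturb}, and we apply Proposition \ref{p-scaling} with $t_0=1$. If $D$ is not pseudo-effective, we use $\mathcal U(\Delta)$ and choose $t_0<1$ such that $D_{t_0}$ is not pseudo-effective. For the corollary, subtract a small multiple of the special fibre from $\Delta$.
\end{proof}

\subsection{Proof of Theorem \ref{t-relative}}
\begin{proof}
Case (1) follows from Theorem \ref{t-mmp}, as every divisor is big over $X$.

In case (2), $D=K_Y+\Delta$ is numerically equivalent over $X$ to the effective exceptional divisor $F=K_Y+\Delta-\pi^*(K_X+\pi_*\Delta)$. An ample $H$ is equivalent to an exceptional divisor $-E$. Choose $t_0<1$ such that every component of $F$ has positive coefficient in $t_0F-(1-t_0)E$. For small $\delta>0$, the pair $(Y,(1-\delta)\Delta)$ is klt and $D_{t_0}\in\mathcal U((1-\delta)\Delta)$. Proposition \ref{p-scaling} gives a model on which $D_{t_0}$ is nef. By the negativity lemma, $F$ has been contracted. So this is a minimal model.

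In case (3), there is an effective exceptional divisor $E$ with $-E$ ample. So every curve over $X$ lies on an exceptional prime divisor $S\subset\lfloor\Delta\rfloor$. Put $\Delta^S=S+(1-\delta)(\Delta-S)$ for small $\delta>0$. Adjunction of the plt pair $(Y,\Delta^S)$ gives a klt pair on the threefold $S^\nu$ \cite[Lemma 2.2]{HW23}, and this pair has a log resolution. Apply \eqref{e-nef} on each $S^\nu$. We find that the nef cone of $Y$ is locally rational polyhedral inside $\mathcal U=\mathbb R_{>0}(K_Y+\Delta)+\mathrm{Amp}(Y/X)$. Moreover, nef $\Q$-divisors in $\mathcal U$ are semiample on each $S^\nu$.

If $K_Y+\Delta$ is not nef, choose a $\Q$-divisor $N\in\mathcal U$ in the interior of a facet of the nef cone. The corresponding extremal ray is negative for $K_Y+\Delta$ and for some $S$. Then $N-\eta S$ is ample for small $\eta>0$, so on each fibre over $X$ we have $\mathbb E(N)\subset S$. The map $S^\nu\to S$ is a universal homeomorphism \cite[Lemma 2.1]{HW23}. Hence $N$ is semiample on all fibres of characteristic $p$, by Theorem \ref{t-quoted}(1). It is semiample on $Y_\Q$ by the base point free theorem, and so on $Y$ by Theorem \ref{t-quoted}(2). As in Proposition \ref{p-scaling}, we obtain an extremal contraction. If it is small, its flip exists by Theorem \ref{t-pl} applied to $(Y,\Delta^S)$.

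The hypotheses of (3) are preserved by each step. All flipping and flipped loci lie in the reduced boundary. By \cite[Theorem 2.14]{HW23}, which holds in every characteristic, a sequence of flips of a four-dimensional $\Q$-factorial dlt pair contains only finitely many flips with this property. So the program terminates.
\end{proof}

\end{document}
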